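\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,tikz}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Hs}{\mathsf H}
\newcommand{\Vs}{\mathsf V}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\cross}{Cross}

\begin{document}

\title{Sharpness of the phase transition for positively\\ associated percolation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
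\maketitle

\begin{abstract}
We consider planar percolation models, discrete or continuous, that are symmetric and positively associated, and whose increasing events decorrelate over macroscopic distances. We prove that every such model has a sharp phase transition under sprinkling. The decorrelation may be arbitrarily slow, and no product, Poisson, Gaussian or Gibbs structure is assumed. This answers a question of Ahlberg, Tassion and Teixeira. More precisely,
\begin{itemize}
\item crossing probabilities tend to zero below a single critical parameter and to one above it, even when decorrelation holds only after a small change of parameter;
\item a critical model has polynomially many pivotal boxes of bounded size;
\item the critical window for Bernoulli or Poisson sprinkling is polynomially narrow, whatever the rate of decorrelation.
\end{itemize}
The proof is a geometric induction on scales and uses no influence inequality.
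\end{abstract}

\tableofcontents

\section{Introduction}

The theory of planar percolation rests on the theorem of Harris~\cite{Har} and Kesten~\cite{Kes80}. For bond percolation on $\Z^2$ it says that large rectangles are crossed with probability close to zero when $p<1/2$, and close to one when $p>1/2$. One expects such an abrupt change in any planar model whose dependence fades with distance, and much work has gone into proving it for one family of models after another.

The usual proof has three parts. A \emph{finite-size criterion} shows that a crossing probability which is close to one at some scale tends to one. \emph{Russo--Seymour--Welsh (RSW) theory} compares rectangles of different shapes. Together they leave a closed interval of parameters, the critical regime, in which crossing probabilities are non-degenerate at all scales. A \emph{threshold argument} then shows that this interval is a point.

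Ahlberg, Tassion and Teixeira~\cite{ATT} carried out this programme for Poisson Boolean percolation with unbounded radii. Their first two steps need little beyond symmetry, positive association and a qualitative decay of correlations, and K\"ohler-Schindler and Tassion~\cite{KT} later removed the decay of correlations from the second. The third step is different. In~\cite{ATT} it applies Talagrand's inequality to independent bits extracted from the Poisson process, and Section~9 of that paper asks for an argument that works outside the Poisson setting. We give one here. It uses the same kind of hypotheses as the first two steps, and no representation of the model by independent variables.

\paragraph{The phase transition for positively associated percolation}

Let $\Oc\subseteq\R^2$ be a random closed set, the \emph{occupied} set, and call its complement \emph{vacant}. It may be a continuum model or the union of the open edges of a bond percolation on $\Z^2$; see Section~\ref{s:prelim} for precise definitions. Let $\Lambda_r(x)=x+[-r,r]^2$ and $\Lambda_r=\Lambda_r(0)$. We write $\cross(a,b)$ for the event that an occupied path crosses $[0,a]\times[0,b]$ from left to right.

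We study families of laws $(\P_t)_{t\in I}$, indexed by an open interval, under three hypotheses.

\begin{description}
\item[(H1) Symmetry and association.] Each $\P_t$ is invariant under translations, right-angle rotations and reflections in the axes, and increasing events are positively correlated.

\item[(H2) Sprinkling.] For $t<t'$, the law $\P_{t'}$ dominates that of $\Oc\cup\mathcal S$, where $\Oc$ has law $\P_t$ and $\mathcal S$ is an independent $\Z^2$-invariant random set. For each integer $h\ge1$, the set $\mathcal S$ fills $\Lambda_h$ with positive probability, and the covariance between the events that it fills $\Lambda_h$ and $\Lambda_h(x)$ tends to zero as $x\to\infty$ in $\Z^2$.
\end{description}
For instance, $\mathcal S$ may be a Bernoulli percolation or a Poisson cloud of discs of any positive density. To state the last hypothesis, let
\begin{equation}\label{e:rho}
\rho_t(R,\kappa,\eps):=\sup\big(\P_t[A\cap B]-\P_{t+\eps}[A]\,\P_{t+\eps}[B]\big),
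\end{equation}
where $A$ and $B$ range over increasing events supported on two subsets of $\Lambda_R$ at distance at least $\kappa R$.
\begin{description}
\item[(H3) Decorrelation.] There is a summable sequence $\eps_k\ge0$ such that $\rho_t(2^k,\kappa,\eps_k)\to0$ as $k\to\infty$, for all $t\in I$ and $\kappa>0$.
\end{description}
The main case is $\eps_k=0$, when \eqref{e:rho} is a supremum of covariances. We call a single law \emph{mixing} if this supremum tends to zero as $R\to\infty$, for every $\kappa>0$. Positive $\eps_k$ allow for strongly correlated models that satisfy only a sprinkled decoupling inequality.

\begin{thm}\label{t:main}
Assume (H1)--(H3). There is a parameter $t_c\in[\inf I,\sup I]$ such that, for every $\kappa>0$,
\begin{enumerate}[(i)]
\item if $t>t_c$, then $\P_t[\cross(\kappa r,r)]\to1$ as $r\to\infty$;
\item if $t<t_c$, then $\P_t[\cross(\kappa r,r)]\to0$ as $r\to\infty$.
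\end{enumerate}
Moreover, the following hold.
\begin{enumerate}[(i)]\setcounter{enumi}{2}
\item Suppose that the errors in (H3) are summable in $k$. Then for $t>t_c$ there is almost surely a unique unbounded occupied component and no unbounded vacant one. For $t<t_c$ the same holds with the two sets exchanged.
\item Suppose that $t_c\in I$, that (H3) holds with $\eps_k=0$ uniformly for $t$ near $t_c$, and that crossing probabilities are continuous in $t$. Then $\P_{t_c}[\cross(\kappa r,r)]$ is bounded away from $0$ and $1$ for large $r$, and $\P_{t_c}$-almost surely all occupied and vacant components are bounded.
\end{enumerate}
\end{thm}

\begin{remark}
The new assertion is that (i) and (ii) hold with the same $t_c$. Parts (iii) and (iv) then follow as in~\cite{ATT}. Neither (H2) nor (H3) can simply be dropped. For (H2), take a constant family of critical laws. For (H3), toss a coin to choose between Bernoulli percolation of small density $t$ and the fully open lattice.
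\end{remark}

\begin{remark}
The mixing coefficient of~\cite{ATT} compares a box with the complement of a larger box, for arbitrary events. Ours allows sets of any shape but involves only increasing events.
\end{remark}

Although no rate of mixing is assumed, the method gives a polynomial bound on the critical window. Let $\Oc^t$ be the union of $\Oc$ with an independent Poisson cloud of unit discs of intensity $t$. On the lattice, open instead each edge independently with probability $1-e^{-t}$.

\begin{thm}\label{t:window}
Let $\Oc$ be symmetric, positively associated and mixing, and suppose that $\P[\cross(r,4r)]$ does not tend to zero. Then there is $\gamma>0$ such that, for every $\kappa>0$,
\[
\lim_{r\to\infty}\P\big[\Oc^{\,r^{-\gamma}}\in\cross(\kappa r,r)\big]=1 .
\]
\end{thm}

Both theorems come from a statement about the geometry of critical models.

\begin{thm}\label{t:gates}
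There are absolute constants $c,\gamma>0$ with the following property. Let $\Oc$ be symmetric, positively associated and mixing, and suppose that $\P[\cross(r,r)]$ is bounded away from $0$ and $1$ for large $r$. Then there is $h\ge1$ such that, for every power of two $R\ge h$, the following holds with probability at least $c$. The rectangle $[-R,R]\times[-R/4,R/4]$ is not crossed from left to right, and there are at least $c(R/h)^\gamma$ points $g\in h\Z^2$ for which filling $\Lambda_h(g)$ creates a crossing.
\end{thm}

We call such boxes \emph{gates}. The point is that $h$ does not grow with $R$. Qualitative mixing gives no control of events of small probability, so we cannot estimate the chance that a given box is a gate. We work only with events whose probability is bounded below, in three steps.

\paragraph{Gluing without independence}
For positively associated laws, the FKG inequality for locally monotone events holds up to a single covariance (Lemma~\ref{l:glue}). Mixing also lets us condition on a cluster, provided that we record it at a fixed macroscopic resolution. These two facts show that the clusters of the left and right sides of a rectangle come within distance $\delta R$ without meeting, with a probability that does not depend on $\delta$.

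\paragraph{Separation of arms}
Near such a contact, we show that most square contours contain no pair of small boxes that is pivotal for the outside configuration. We can then replace the inside of the contour, at bounded cost, by two small copies of the event in Theorem~\ref{t:gates}.

\paragraph{Counting gates}
We use this replacement twice, each time counting the places where it can be performed. The first use shows that there are many contacts. The second shows that the number of gates doubles over a bounded range of scales, with no loss in the probability $c$.

\paragraph{Other examples}
Section~\ref{s:models} checks the hypotheses for a few models. One is the Boolean model with radii given by a random field~\cite{AT}, for which the question of sharpness is raised in~\cite{ATT}.

\paragraph{Some previous works on the problem}
The threshold arguments that we know of all use a specific structure of the law. Independent variables underlie~\cite{Kes80,Rus,Tal}, and Poisson processes underlie~\cite{BR,ATT,LPY}. The results of~\cite{GG,BD,DRT} need the FKG lattice condition, which is much stronger than positive association and fails in general after sprinkling. Planar Gaussian fields are treated in~\cite{MRV}, even without association, and short-range dependence in~\cite{HM}. Baldasso~\cite{Bal} gives abstract hypotheses that rule out percolation at criticality. Theorem~\ref{t:main} does not contain all of these results, since (H2) need not hold in the stated form for Voronoi or Gaussian models.

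Several of our tools adapt older ideas. The locally monotone FKG inequality and the separation of arms are due to Kesten~\cite{Kes87} for product measures. That covariances control dependence under association goes back to Newman~\cite{New}. Lemma~\ref{l:pivotal} adapts the estimate of Aizenman, Kesten and Newman~\cite{AKN}, with the gain from a small revealment found by Garban~\cite[Appendix~B]{SS}; see also~\cite{BN}. Local modification of pivotal configurations is in the spirit of Aizenman and Grimmett~\cite{AG}. Apart from standard facts, the only result we quote in the proofs of Theorems~\ref{t:main}--\ref{t:gates} is the RSW theorem of~\cite{KT}.

\paragraph{Organization of the paper}
Section~\ref{s:prelim} fixes notation. Section~\ref{s:finite} recalls the finite-size criterion and the RSW theorem. Section~\ref{s:sharp} contains the induction on scales. The main theorems are deduced in Section~\ref{s:proofs}, and Sections~\ref{s:models} and~\ref{s:open} discuss examples and open problems.

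\section{Notation and preliminary results}\label{s:prelim}

Distances are measured in the supremum norm, and $\Lambda^\circ$ is the interior of $\Lambda$. The letters $c$ and $C$ denote positive constants whose values may vary.

\subsection{Definition of the process}

A \emph{configuration} is a closed set $\omega\subseteq\R^2$ whose intersection with every square is semialgebraic. Locally finite unions of discs, polygons and segments are examples. This assumption serves only to make the topology tame: within a polygonal region there are finitely many components, and they are path connected.

We consider two cases. In the \emph{continuum case}, translation invariance refers to all translations, and a set \emph{fills} a box if it contains it. In the \emph{lattice case}, $\Oc$ and $\mathcal S$ are unions of closed edges of $\Z^2$, translations are by $\Z^2$, and a set fills a box if it contains all its edges. A law is \emph{symmetric} if it has the invariances listed in (H1).

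An event is \emph{increasing} if it is preserved when $\omega$ is enlarged, and \emph{decreasing} if its complement is increasing. It is \emph{supported} on a set $K$ if it depends only on $\omega\cap K$.

\subsection{Crossing events}

A closed rectangle has either an occupied horizontal crossing or a vacant vertical crossing, and never both. Let $\cross^\star(a,b)$ be the vacant analogue of $\cross(a,b)$. For a symmetric law we set
\[
q(r):=1-\P[\cross(4r,r)],\qquad q^\star(r):=1-\P[\cross^\star(4r,r)]=\P[\cross(r,4r)].
\]
In these two quantities $r$ is always a power of four.

\subsection{Decay of spatial correlations}

The next lemma replaces independence throughout the paper.

\begin{lma}\label{l:glue}
Let $\P$ be positively associated.
\begin{enumerate}[(i)]
\item Let $f$ and $g$ be functions, bounded by one, of increasing events $A_1,\dots,A_k$ and $B_1,\dots,B_k$ respectively. Then $|\Cov(f,g)|\le C_k\max\Cov(A,B)$, where $A$ ranges over the intersections of the $A_i$ and $B$ over those of the $B_i$.
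\item If $A^+$ and $B$ are increasing and $A^-$ is decreasing, then
\[
\P[A^+\cap A^-\cap B]\ \ge\ \P[A^+\cap A^-]\,\P[B]-|\Cov(A^-,B)|.
\]
The same holds with the words increasing and decreasing exchanged.
\end{enumerate}
\end{lma}

\begin{proof}
For (i), expand $f$ and $g$ as polynomials in the indicators. Each monomial is the indicator of an increasing event, and the covariances of such events are non-negative. For (ii), let $A=(A^-)^c$ and write $\ind_{A^+\cap A^-}=\ind_{A^+\cup A}-\ind_A$. The event $A^+\cup A$ is increasing, so its covariance with $B$ is non-negative.
\end{proof}

Note that in (ii) the support of $A^+$ is arbitrary.

Under (H2), the function $t\mapsto\P_t[A]$ is non-decreasing for increasing $A$. Put $\Delta_k(A,t):=\P_{t+\eps_k}[A]-\P_t[A]$. If $A$ and $B$ are increasing and supported on subsets of $\Lambda_{2^k}$ at distance at least $\kappa2^k$, then
\begin{equation}\label{e:desprinkle}
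\Cov_t(A,B)\le\rho_t(2^k,\kappa,\eps_k)+\Delta_k(A,t)+\Delta_k(B,t),
\qquad \int_a^b\Delta_k(A,t)\,dt\le\eps_k ,
\end{equation}
whenever $[a,b+\eps_k]\subseteq I$. Thus (H3) gives true decorrelation at almost every $t$, provided that we examine only boundedly many events at each scale.

\section{Finite-size criterion and box-crossing}\label{s:finite}

This section contains no new ideas. Let $\P$ be symmetric and positively associated. Consider the strips $[0,16r]\times[0,r]$ and $[0,16r]\times[3r,4r]$. Let $\chi(r)$ be the larger of two covariances: that between their occupied horizontal crossings, and that between their vacant horizontal crossings.

\begin{prop}\label{p:finite}
Suppose that $\chi(r)\le1/400$ for all $r\ge r_0$, and that $q(r)\le1/200$ for some $r\ge r_0$. Then, for all $k\ge0$,
\begin{equation}\label{e:finite}
q(4^kr)\le1/200\quad\text{and}\quad q(4^kr)\le2^{-k}+2\sup_{r'\ge r}\chi(r').
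\end{equation}
If $\chi$ tends to zero then so does $q$, and if $\chi$ is summable then so is $q$. The same holds for $q^\star$.
\end{prop}

\begin{proof}
Five long horizontal crossings and four vertical ones produce a crossing of a strip, so each strip fails to be crossed with probability at most $9q(r)$. Hence $q(4r)\le81q(r)^2+\chi(r)$. Under the hypotheses this keeps $q$ below $1/200$ and gives $q(4r)\le q(r)/2+\chi(r)$. All the claims follow.
\end{proof}

By the same gluing, $q(r)\to0$ implies $\P[\cross(\kappa r,r)]\to1$ for all $\kappa$, along all real $r$. Likewise $q^\star(r)\to0$ implies $\P[\cross(\kappa r,r)]\to0$.

\begin{thm}[K\"ohler-Schindler and Tassion~{\cite[Theorem~1]{KT}}]\label{t:rsw}
There is an increasing homeomorphism $\psi$ of $[0,1]$ such that $\P[\cross(4r,r)]\ge\psi(\P[\cross(r,4r)])$ for every symmetric, positively associated bond percolation on $\Z^2$ and every even $r\ge2$.
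\end{thm}

The inequality extends to the continuum case. Declare an edge of $k^{-1}\Z^2$ open if it is within distance $1/k$ of $\Oc$. This bond percolation is symmetric and positively associated. If $\Oc$ crosses a rectangle with integer corners, then so does each approximation. If infinitely many approximations cross it, then so does $\Oc$, by compactness. Hence the crossing probabilities converge as $k\to\infty$.

By duality, there is therefore an absolute constant $c_0>0$ such that, for $r\ge4$, the bounds $q(r)\ge1/200$ and $q^\star(r)\ge1/200$ imply
\begin{equation}\label{e:bxp}
\P[\cross(4r,r)]\ge c_0\quad\text{and}\quad\P[\cross^\star(4r,r)]\ge c_0 .
\end{equation}
When \eqref{e:bxp} holds on the relevant scales, positive association bounds from below the probability of crossing any rectangle, in either set, in terms of its aspect ratio alone.

We will use this as follows. A \emph{network} is a finite union of horizontal and vertical segments. To \emph{draw} it in the occupied or in the vacant set is to ask that the $\beta$-neighbourhood of each segment be crossed lengthwise in that set, for a given small $\beta$. The crossings belonging to two perpendicular segments that touch must intersect. The probability of drawing a network is at least a constant that is unchanged when the network and $\beta$ are dilated together.

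\section{Sharpness of the phase transition}\label{s:sharp}

\subsection{Gates}

Let $R$ be a power of two, and consider the two arms of a cross,
\[
\Hs:=[-R,R]\times[-R/4,R/4],\qquad \Vs:=[-R/4,R/4]\times[-R,R].
\]
Let $D$ be the event that $\Vs$ has a vacant vertical crossing. Let $\Lc$ and $\Rc$ be the sets of points joined by an occupied path in $\Hs$ to its left and right side, respectively. On $D$ they are disjoint. Define the increasing event
\[
T_w(z):=\{\Lambda_w(z)\text{ meets both }\Lc\text{ and }\Rc\}.
\]
For a power of two $h$, the set of \emph{$h$-gates} is $\Gamma_h:=\{g\in h\Z^2:T_h(g)\text{ occurs}\}$. Filling the box of a gate creates a horizontal crossing of $\Hs$. Our induction concerns the event
\[
G(R,h,n):=D\cap\{|\Gamma_h|\ge n\}.
\]
It is the intersection of a decreasing event supported on $\Vs$ and an increasing event supported on $\Hs$. Each of the two rectangles protrudes from the other, which will allow us to glue paths to all four ends.

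\begin{prop}\label{p:step}
There are absolute constants $c_1,\eta_0>0$ and powers of two $M,N$ with the following property. Let $h\le R$ be powers of two with $R\ge N$, and put $n(r):=2^{\lfloor\log_M(r/h)\rfloor}$. There is a list $\mathcal A(R,h)$ of at most $N$ pairs of increasing events, each pair supported on subsets of $\Lambda_R$ at distance at least $R/N$, such that the following holds for every symmetric and positively associated $\P$. Suppose that
\begin{enumerate}[(a)]
\item \eqref{e:bxp} holds for all powers of four in $[R/N,R]$;
\item every pair in $\mathcal A(R,h)$ has covariance at most $\eta_0$;
\item $\P[G(r,h,n(r))]\ge c_1/2$ for all powers of two $r$ with $h\le r<R$.
\end{enumerate}
Then $\P[G(R,h,n(R))]\ge c_1/2$.
\end{prop}

The rest of this section proves the proposition, under assumption (a).

\medskip\noindent\emph{Convention on errors.}
We apply Lemma~\ref{l:glue} only to events specified by $R$, $h$ and some geometric data, such as boxes, networks and unions of grid squares. After rescaling by $R$, these data belong to a finite set that is determined by the constants of the proof and does not depend on $\P$. We let $\mathcal A(R,h)$ be the list of all pairs of increasing events whose covariances arise in this way, and we let $\eta$ be the largest of these covariances. The symbol $o(1)$ denotes a term that tends to zero with $\eta$, uniformly in $R$, $h$ and $\P$, once the other constants are fixed. The constants $N$ and $\eta_0$ are chosen last. In particular $o(1)$ may depend on $M$, but the constants $c$, $C$, $c_1$ and $C_1$ below do not.

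\subsection{Existence of contacts}

\begin{lma}\label{l:contact}
There is an absolute constant $c_1>0$ such that, for every power of two $s\in[R/(2M),R/64]$,
\[
\P\big[D\cap\{T_s(x)\text{ for some }x\in\Lambda_{R/16}\}\big]\ge2c_1-o(1).
\]
\end{lma}

\begin{proof}
For $a,b\in[R/8,R/4]$, let $D(a,b)$ be the event that $X:=[-a,a]\times[-b,b]$ has a vacant vertical crossing. Let $F(a,b)$ be the increasing event that, for some $x\in\Lambda_{R/16}$, the box $\Lambda_s(x)$ is joined to the left side of $X$ within $[-a,R/8]\times[-b,b]$ and to the right side of $X$ within $[-R/8,a]\times[-b,b]$. We first show that
\begin{equation}\label{e:contact}
\P[F(a,b)\cap D(a,b)]\ge c_2-o(1)
\end{equation}
for an absolute constant $c_2>0$.

Put $u=R/64$. Let $L$ be the set of points joined to the left side of $X$ by an occupied path in $X$. Let $J$ be the event that $L$ contains a vertical crossing of $[-3u,-2u]\times[-u,u]$. Let $U$ be the union of the closed squares of the grid $(s/2)\Z^2$ that meet $L$ or the left side of $X$. Call a value $U_0$ of $U$ \emph{admissible} if it lies in $\{x_1\le s/2\}$.

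The event $J$ is implied by two occupied crossings in $\{x_1\le-2u\}$. A vacant vertical crossing of $[-u,0]\times[-b,b]$ makes $U$ admissible. By Lemma~\ref{l:glue}(i),
\begin{equation}\label{e:hull}
\sum_{U_0\text{ admissible}}\P[J\cap\{U=U_0\}]\ge c-o(1).
\end{equation}
Since $L$ lies in the interior of $U$, the event $J\cap\{U=U_0\}$ is unchanged if $L$ is computed from $\omega\cap U_0$. It is therefore a function of boundedly many increasing events supported on $U_0$.

Let $U_0^+$ be the closed $(s/2)$-neighbourhood of $U_0$, and let $A(U_0)$ be the event that $\omega\cup U_0^+$ crosses $[-3u,a]\times[-u,u]$ horizontally. This event is increasing, has probability at least $c$, and is supported at distance $s/2$ from $U_0$. By Lemma~\ref{l:glue}(i), the sum in \eqref{e:hull} remains at least $c'-o(1)$, with $c'>0$ absolute, when each term is intersected with $A(U_0)$.

Suppose that $J\cap\{U=U_0\}\cap A(U_0)$ occurs with $U_0$ admissible. Then $D(a,b)$ holds. By $J$, the crossing in $A(U_0)$ meets $L$. Follow it from its right end until it first reaches $U_0^+$, at a point $x$. This part of the crossing is occupied in $\omega$, and $x\in\Lambda_{3u}$ is within distance $s$ of $L$. Hence $F(a,b)$ holds, which proves \eqref{e:contact}.

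It remains to make the four arms protrude. Let $k=\lceil2/c_2\rceil$ and $\ell=R/(8k)$, and put $a_i=R/8+i\ell$ and $b_i=R/4-i\ell$ for $0\le i\le k$. The events $F(a_i,b_i)$ decrease in $i$, so for some $i<k$ two consecutive ones differ in probability by at most $c_2/2$. By \eqref{e:contact},
\[
\P[F(a_i+\ell,b_i-\ell)\cap D(a_i,b_i)]\ge c_2/2-o(1).
\]
We now ask for an occupied vertical crossing of $[-a_i-\ell,-a_i-\ell/2]\times[-b_i+\ell,b_i-\ell]$, an occupied horizontal crossing of $[-R,-a_i-\ell/2]\times[-b_i+\ell,b_i-\ell]$, and their mirror images on the right. These are at distance $\ell/2$ from the support of $D(a_i,b_i)$.

Next we ask for a vacant horizontal crossing of $[-a_i,a_i]\times[b_i-\ell/2,b_i]$, a vacant vertical crossing of $[-a_i,a_i]\times[b_i-\ell/2,R]$, and their mirror images below. These are at distance $\ell/2$ from the supports of all the increasing events.

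By two applications of Lemma~\ref{l:glue}(ii), all of this happens with probability at least $2c_1-o(1)$. The new crossings extend the occupied arms to the ends of $\Hs$, and the vacant crossing to the ends of $\Vs$.
\end{proof}

A contact at resolution $h/2$ gives an $h$-gate, namely the nearest point of $h\Z^2$. We apply the lemma at all scales between $R/M$ and $R$. For $\eta$ small this gives
\begin{equation}\label{e:base}
\P[G(r,h,1)]\ge c_1\qquad\text{for all powers of two with }R/M\le h\le r\le R.
\end{equation}

\subsection{Controlling the pivotal boxes}

In this subsection and the next, $w\in[R/M,R/256]$ is a power of two and $z\in\Lambda_{R/8}\cap\Z^2$. Put $\Sigma:=\Lambda_{5w}(z)$, and note that $\Lambda_{16w}(z)\subseteq\Hs\cap\Vs$.

We call an increasing event $F$ \emph{exterior} if $\omega\in F$ implies $\omega'\in F$ whenever $\omega$ and $\omega'$ agree outside $\Sigma^\circ$ and any two points of $\partial\Sigma$ joined in $\omega\cap\Sigma$ are also joined in $\omega'\cap\Sigma$. For a box $X$, write $F_X:=\{\omega:\omega\cup X\in F\}$. We say that $X$ is \emph{pivotal} for $F$ if $\omega\in F_X\setminus F$.

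The next lemma shows that pivotal boxes are much too few to cover a curve of length $w$.

\begin{lma}\label{l:pivotal}
For every $\eps>0$ there is $\delta_0>0$ such that the following holds for each fixed $\delta\le\delta_0$, with $b=\delta w$. Let $F$ be an exterior event, or an event $F'_X$ with $F'$ exterior and $X\subseteq\Sigma^\circ$ a box. Let $W$ be the intersection of an increasing and a decreasing event, both supported outside $\Lambda_{6w}^\circ(z)$. Then
\[
\sum_{y\in(z+b\Z^2)\cap\Lambda_{4w}(z)}\P\big[W\cap\{\Lambda_{20b}(y)\text{ is pivotal for }F\}\big]\le\frac\eps\delta\,\P[W]+o(1).
\]
\end{lma}

\begin{proof}
Let $O_y$ be the event that an occupied circuit in $\Lambda_{40b}(y)$ surrounds $\Lambda_{20b}(y)$, and let $\xi_y:=\ind_{O_y}-\P[O_y]$. On $O_y$, adding $\Lambda_{20b}(y)$ to the configuration creates no new connection between points of $\partial\Sigma$. Hence $F$ and $F_{\Lambda_{20b}(y)}$ coincide on $O_y$. Apply Lemma~\ref{l:glue}(ii) to $W\cap F_{\Lambda_{20b}(y)}$ and $O_y$, noting that the decreasing part of $W$ is supported away from $O_y$. Since $\P[O_y]\ge c$, we get
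\begin{equation}\label{e:pivcov}
\E[\ind_W\ind_F\,\xi_y]\ge c\,\P\big[W\cap\{\Lambda_{20b}(y)\text{ is pivotal for }F\}\big]-o(1).
\end{equation}

Let $N_y:=\Lambda_{50b}(y)$, and let $V_y$ be the event that an occupied path joins $\partial\Sigma$ to $N_y$. It is supported on $\Sigma\setminus N_y^\circ$. If $V_y$ fails, then removing $N_y^\circ$ from $\omega$ does not affect $F$. This is clear for exterior events. For $F=F'_X$ it holds because a connection between two points of $\partial\Sigma$ through $X$ needs only $X$ and the components of $\omega\cap\Sigma$ that touch $\partial\Sigma$. Thus $\ind_W\ind_F\ind_{V_y^c}$ is a function of boundedly many increasing events supported outside $N_y^\circ$, and its product with $\xi_y$ has mean $o(1)$. With $S:=\sum_y\xi_y\ind_{V_y}$, Lemma~\ref{l:glue}(i) gives
\begin{equation}\label{e:pivS}
\sum_y\E[\ind_W\ind_F\,\xi_y]\le\E[\ind_W|S|]+o(1)\le\P[W]\,\E[S^2]^{1/2}+o(1).
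\end{equation}

To bound $\E[S^2]$, take $y$ and $y'$ with $N_y\cap N_{y'}=\varnothing$. Let $A$ be the event that $\partial\Sigma$ is joined to $N_y$ off $N_{y'}^\circ$, and define $A'$ symmetrically. A path from $\partial\Sigma$ reaches one of the two boxes first, so
\[
\ind_{V_y}\ind_{V_{y'}}=\ind_A\ind_{V_{y'}}+\ind_{A^c}\ind_{A'}\ind_{V_y}.
\]
The first term times $\xi_y$ is supported outside $N_{y'}^\circ$, and the second term times $\xi_{y'}$ is supported outside $N_y^\circ$. Hence $\E[\xi_y\xi_{y'}\ind_{V_y}\ind_{V_{y'}}]=o(1)$. Only pairs of neighbouring boxes remain, and so
\[
\E[S^2]\le C\delta^{-2}\max_y\P[V_y]+o(1).
\]
Finally, there are $c\log(1/\delta)$ well-separated annuli between $N_y$ and $\partial\Sigma$, and each contains a vacant circuit with probability at least $c$. This gives $\P[V_y]\le C\delta^c+o(1)$. The lemma now follows from \eqref{e:pivcov} and \eqref{e:pivS}.
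\end{proof}

\subsection{Inserting gates}

Let $h\le w/4$ be a power of two, and suppose that $z\in h\Z^2$. Given integers $m,n\ge1$ and a set $U\subseteq\R^2$, consider the decreasing event
\begin{equation}\label{e:E}
E:=D\cap\{|\Gamma_h\cap U|<m\}.
\end{equation}
Put $z_\pm:=z\pm(0,w)$. Let $\mathcal I(z,w)$ be the event that
\begin{itemize}
\item $D$ holds and $|(\Gamma_h\cap U)\setminus\Lambda_{6w}(z)|<m$, and
\item each of the boxes $\Lambda_{w/2}(z_+)$ and $\Lambda_{w/2}(z_-)$ contains at least $n$ points of $\Gamma_h$.
\end{itemize}

\begin{lma}\label{l:insert}
There is an absolute constant $C_1$ such that, if $\P[G(w/4,h,n)]\ge c_1/2$, then
\[
\P[E\cap T_w(z)]\le C_1\,\P[\mathcal I(z,w)]+2^{-9}\,\P[E\cap T_{16w}(z)]+o(1).
\]
\end{lma}

\begin{proof}
Let $F$ be the event that the first item in the definition of $\mathcal I(z,w)$ fails. It is exterior, and it is disjoint from $E$.

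\smallskip\noindent\emph{Step 1: the outside event.}
Let
\[
W:=T_{16w}(z)\cap\{\omega\setminus\Lambda^\circ_{6w}(z)\in E\}.
\]
This event contains $E\cap T_w(z)$ and has the form required in Lemma~\ref{l:pivotal}. Suppose that $W$ occurs and that a vacant circuit in $\Lambda_{8w}(z)$ surrounds $\Lambda_{7w}(z)$. Then no path from the sides of $\Hs$ or $\Vs$ enters $\Lambda_{6w}(z)$, so $E$ holds. The circuit is away from the support of $T_{16w}(z)$, so Lemma~\ref{l:glue}(ii) gives
\begin{equation}\label{e:W}
\P[W]\le C_2\,\P[E\cap T_{16w}(z)]+o(1)
\end{equation}
with $C_2$ absolute.

\smallskip\noindent\emph{Step 2: a good contour.}
We choose dyadic constants $\delta\ll\delta'\ll1$ below, and put $b=\delta w$ and $b'=\delta'w$. Call $r\in b\Z\cap[2w,3w]$ \emph{good} if
\begin{equation}\label{e:good}
\omega\cup\Lambda_{20b}(x)\cup\Lambda_{20b}(y)\notin F\qquad\text{for all }x,y\in(z+b\Z^2)\cap\partial\Lambda_r(z).
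\end{equation}
Let $\mathcal P$ be the set of $x'\in(z+b'\Z^2)\cap\Lambda_{4w}(z)$ for which $\Lambda_{20b'}(x')$ is pivotal for $F$. For every $x'$ in this grid, let $\mathcal P(x')$ be the set of $y\in(z+b\Z^2)\cap\Lambda_{4w}(z)$ for which $\Lambda_{20b}(y)$ is pivotal for $F_{\Lambda_{20b'}(x')}$.

Suppose that $\omega\notin F$, and that $\partial\Lambda_r(z)$ is at distance more than $b'$ from $\mathcal P$ and avoids every $\mathcal P(x')$. Then $r$ is good: given $x$, take $x'$ nearest to it and use $\Lambda_{20b}(x)\subseteq\Lambda_{20b'}(x')$. There are at least $1/\delta$ radii. So if none is good, then
\[
3\delta'|\mathcal P|+\delta\sum_{x'}|\mathcal P(x')|\ge1 .
\]
By Lemma~\ref{l:pivotal}, we can fix first $\delta'$ and then $\delta$, both absolute, so that the left side has expectation at most $2^{-9}C_2^{-1}\P[W]+o(1)$ on the event $W$. With \eqref{e:W} and Markov's inequality,
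\begin{equation}\label{e:bad}
\P[E\cap T_w(z)\cap\{\text{no radius is good}\}]\le2^{-9}\,\P[E\cap T_{16w}(z)]+o(1).
\end{equation}

Now suppose that $T_w(z)$ holds and that $r$ is good. Stop the paths from the two ends of $\Hs$ when they first reach $\partial\Lambda_r(z)$. Let $x$ and $y$ be grid points of this contour within distance $b$ of their endpoints. Then $|x-y|>40b$, since otherwise the configuration in \eqref{e:good} would cross $\Hs$. Put $B_x=\Lambda_{10b}(x)$ and $B_y=\Lambda_{10b}(y)$. Both of the following events occur:
\begin{align*}
A^+&:=\big\{\text{in }\Hs\setminus\Lambda_r^\circ(z),\text{ the left side is joined to }\Lambda_b(x)\text{ and the right side to }\Lambda_b(y)\big\},\\
A^-&:=\{\hat\omega\notin F\},\qquad\text{where }\hat\omega:=\big(\omega\setminus\Lambda^\circ_{r-3b}(z)\big)\cup B_x\cup B_y .
\end{align*}
The first is increasing and supported outside $\Lambda_r^\circ(z)$. The second is decreasing and supported outside $\Lambda^\circ_{r-3b}(z)\cup B_x^\circ\cup B_y^\circ$. The number of triples $(r,x,y)$ is an absolute constant. By \eqref{e:bad}, it is therefore enough to show, for each triple with $|x-y|>40b$, that
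\begin{equation}\label{e:goal}
\P[A^+\cap A^-]\le C\,\P[\mathcal I(z,w)]+o(1).
\end{equation}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=.5]
\draw[gray] (-5,-5) rectangle (5,5);
\foreach \y in {2,-2}{
 \fill[gray!35] (-1,\y-.25) rectangle (1,\y+.25);
 \fill[gray!35] (-.25,\y-1) rectangle (.25,\y+1);
 \draw[densely dotted,thick] (-.3,\y+.75)--(.3,\y+.75) (-.3,\y-.75)--(.3,\y-.75);}
\foreach \s in {1,-1}{
 \draw[gray] (3.8*\s,-1.2) rectangle (6.2*\s,1.2);
 \draw[thick] (8.5*\s,.8) .. controls (7.5*\s,1.4) and (6.3*\s,-.5) .. (5*\s,0);
 \draw[thick] (4.6*\s,-.4) rectangle (5.4*\s,.4);
 \draw[thick] (4.6*\s,0)--(2.5*\s,0) (.75*\s,2)--(2.5*\s,2)--(2.5*\s,-2)--(.75*\s,-2)
   (.75*\s,1.7)--(.75*\s,2.3) (.75*\s,-1.7)--(.75*\s,-2.3);
 \draw[densely dotted,thick] (-4.6,.9*\s)--(-4.6,4.6*\s)--(4.6,4.6*\s)--(4.6,.9*\s) (0,4.6*\s)--(0,2.75*\s);}
\draw[densely dotted,thick] (0,1.25)--(0,-1.25);
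\node at (-6.4,-1.8) {$B_x$};\node at (6.4,-1.8) {$B_y$};\node at (6.6,4.6) {$\Lambda_r(z)$};
\end{tikzpicture}
\caption{The construction in Step~3, not to scale. Solid paths are occupied and dotted paths are vacant. Each shaded cross carries a copy of $G(w/4,h,n)$.}\label{f:insert}
\end{figure}

\smallskip\noindent\emph{Step 3: the construction.}
See Figure~\ref{f:insert}. Let $a=w/4$. Let $G_\pm$ be the translates of $G(a,h,n)$ by $z_\pm$, and let $\Hs_\pm$ and $\Vs_\pm$ be the corresponding rectangles.

Removing $\Lambda^\circ_{8b}(x)$ and $\Lambda^\circ_{8b}(y)$ from $\partial\Lambda_{r-2b}(z)$ leaves two arcs. Join them by a simple axis-parallel curve inside $\Lambda_{r-2b}(z)$ that avoids $B_x\cup B_y$ and runs along the vertical axes of $\Vs_+$ and $\Vs_-$. Choose it so that the left ends of $\Hs_\pm$ lie on the same side of it as $x$, and the right ends on the same side as $y$.

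The \emph{vacant network} consists of the two arcs, of this curve without its parts at height less than $3a/4$ from $z_+$ or $z_-$, and of four horizontal segments spanning $\Vs_\pm$ at those heights. It is disjoint from $\Hs_\pm$.

The \emph{occupied network} has two components. The first joins the square $\partial\Lambda_{2b}(x)$ to two vertical segments that span $\Hs_+$ and $\Hs_-$ at distance $3a/4$ to the left of their centres. The second does the same for $y$, on the right. We choose both inside $\Lambda_{r-4b}(z)\cup\Lambda_{7b}(x)\cup\Lambda_{7b}(y)$, disjoint from $\Vs_\pm$ and from the vacant network. This is possible because they lie on opposite sides of the curve.

Up to translation and dilation by $w$ there are only finitely many such pictures. We may therefore draw the networks with $\beta=cw$, where $\beta$ is much smaller than all the gaps in the picture. Let $B^+$ and $B^-$ be the resulting increasing and decreasing events. Each has probability at least $c$.

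The events $G_+$, $G_-$ and $A^+\cap A^-$ have separated supports. The support of $B^+$ is separated from those of $A^-$ and of the decreasing parts of $G_\pm$. The support of $B^-$ is separated from those of $A^+$, of $B^+$ and of the increasing parts of $G_\pm$. Using Lemma~\ref{l:glue}(i), and then Lemma~\ref{l:glue}(ii) twice, we obtain
\begin{equation}\label{e:all}
\P[A^+\cap A^-\cap G_+\cap G_-\cap B^+\cap B^-]\ge c\,(c_1/2)^2\,\P[A^+\cap A^-]-o(1).
\end{equation}

\smallskip\noindent\emph{Step 4: the event in \eqref{e:all} implies $\mathcal I(z,w)$.}
The vacant paths along the two arcs, together with $B_x$ and $B_y$, bound a topological quadrilateral $Q\subseteq\Lambda_r(z)$ that contains $\Lambda_{r-3b}(z)\setminus(B_x\cup B_y)$. The rest of the vacant network and the vacant crossings of $\Vs_\pm$ separate $B_x$ from $B_y$ within $Q$. So an occupied path that avoids $B_x^\circ\cup B_y^\circ$ and visits $\Lambda^\circ_{r-3b}(z)$ is confined to $Q$. It can neither reach $\partial\Sigma$ nor meet both $B_x$ and $B_y$.

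Take an occupied path in $\Sigma$ between two points of $\partial\Sigma$. If it avoids $B_x\cup B_y$, it lies in $\hat\omega$. Otherwise its parts before the first and after the last visit to $B_x\cup B_y$ lie in $\hat\omega$. If it meets both boxes, a minimal subpath between them also lies in $\hat\omega$. In all cases its endpoints are joined in $\hat\omega\cap\Sigma$. Since $F$ is exterior and $\hat\omega\notin F$, we get $\omega\notin F$. This is the first requirement of $\mathcal I(z,w)$.

For the second, consider $\Hs_+$; the argument for $\Hs_-$ is the same. The arms in $A^+$ meet the circuits around $\Lambda_b(x)$ and $\Lambda_b(y)$. Hence $\Hs_+$ has a vertical crossing $\sigma\subseteq\Lc$ to the left of $\Vs_+$, and another one, contained in $\Rc$, to the right of $\Vs_+$.

Let $g$ be one of the gates of $G_+$. Then $\Lambda_h(g)$ contains points $p$ and $p'$ joined within $\Hs_+$ to its left and right end, respectively. The vacant crossing of $\Vs_+$ forces $p'$ to lie to the right of $\sigma$. If the path to $p$ meets $\sigma$, then $p\in\Lc$. If not, then $p$ lies to the left of $\sigma$, and the segment $[p,p']\subseteq\Lambda_h(g)$ meets $\sigma$. Either way $\Lambda_h(g)$ meets $\Lc$, and by symmetry it meets $\Rc$. Thus $g\in\Gamma_h$, and $|g-z_+|\le a+h\le w/2$.

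This proves \eqref{e:goal}, and with it the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{p:step}}

Choose integers $K$, and then $J\ge3$, such that
\begin{equation}\label{e:KJ}
\frac{578C_1+65}{K}\le\frac{c_1}4,\qquad \frac{578C_1K(K^2+2)+65}{J-2}\le\frac{c_1}4 .
\end{equation}
Set $w_j:=16^{-j}R$, $s:=w_J$ and $M:=4\cdot16^J$. If $R<Mh$ then $n(R)=1$, and the conclusion follows from \eqref{e:base}. So assume that $h\le R/M=s/4$.

For an event $E$ as in \eqref{e:E} and a set $Z\subseteq s\Z^2\cap\Lambda_{R/8}$, define
\[
X_j:=\Big(\frac s{w_j}\Big)^2\sum_{z\in Z}\P[E\cap T_{w_j}(z)],\qquad
Y_j:=\Big(\frac s{w_j}\Big)^2\sum_{z\in Z}\P[\mathcal I(z,w_j)].
\]
Since $|Z|\le(R/2s)^2$, we have $X_1\le64$. Whenever Lemma~\ref{l:insert} applies at scale $w_j$, summing it over $Z$ gives
\begin{equation}\label{e:rec}
X_j\le C_1Y_j+\tfrac12X_{j-1}+o(1).
\end{equation}
We use this inequality for two choices of $E$.

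\medskip\noindent\emph{There are many contacts.}
Take gates of size $s$, with $U=\Lambda_{R/8}$, $m=K$ and $n=1$, and let $Z=s\Z^2\cap\Lambda_{R/10}$. By \eqref{e:base}, inequality \eqref{e:rec} holds for $2\le j\le J-1$. Summing over $j$,
\begin{equation}\label{e:sum}
\sum_{j=2}^{J-1}X_j\le2C_1\sum_{j=2}^{J-1}Y_j+65
\end{equation}
for $\eta$ small.

We bound the right side one configuration at a time. Let $\Gamma=\Gamma_s\cap\Lambda_{R/8}$, and call $j$ \emph{active} if $\mathcal I(z,w_j)$ holds for some $z\in Z$. For an active $j$, the set $\Gamma$ is covered by $K$ boxes of radius $6w_j$, and it contains two points whose distance lies in $[w_j,3w_j]$. Every $z$ for which $\mathcal I(z,w_j)$ holds is within distance $2w_j$ of $\Gamma$. So there are at most $289K(w_j/s)^2$ such $z$.

Let $j^*$ be the largest active index, and fix a cover of $\Gamma$ by $K$ boxes of radius $6w_{j^*}$. For each active $j\le j^*-2$, two of their centres are at a distance in $[w_j/2,4w_j]$. These intervals are disjoint, so at most $K^2+2$ indices are active. Hence
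\[
\sum_{j=2}^{J-1}Y_j\le289K(K^2+2).
\]

Let $\mathcal C$ be the event of Lemma~\ref{l:contact} at resolution $s/2$, so that $\P[\mathcal C]\ge c_1$. On $\mathcal C$, the event $T_{w_j}(z)$ holds for all $z\in s\Z^2$ within distance $w_j/2$ of the contact. There are at least $(w_j/s)^2$ such points, and they belong to $Z$. Thus $X_j\ge\P[E\cap\mathcal C]$ for $2\le j\le J-1$. By \eqref{e:sum} and \eqref{e:KJ}, we get $\P[E\cap\mathcal C]\le c_1/4$. Since $\mathcal C\subseteq D$, the event
\[
\mathcal C':=D\cap\{|\Gamma_s\cap\Lambda_{R/8}|\ge K\}
\]
has probability at least $3c_1/4$.

\medskip\noindent\emph{The number of gates doubles.}
Now take gates of size $h$, with $U=\R^2$, $n=n(R)/2$ and $m=2n$, and let $Z=s\Z^2\cap\Lambda_{R/8}$. For $2\le j\le J$ we have $w_j/4\ge R/M\ge h$, and so $n(w_j/4)\ge n$. By assumption (c), inequality \eqref{e:rec} holds for these $j$.

Suppose that $\mathcal I(z,w_j)$ and $\mathcal I(z',w_j)$ both hold. There are at least $2n$ gates in $\Lambda_{2w_j}(z')$, and fewer than $2n$ outside $\Lambda_{6w_j}(z)$. Hence $|z-z'|\le8w_j$, and so $Y_j\le289$. Iterating \eqref{e:rec} gives $X_J\le578C_1+65$ for $\eta$ small.

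On the other hand $w_J=s$, so $X_J\ge K\,\P[E\cap\mathcal C']$. By \eqref{e:KJ}, we get $\P[E\cap\mathcal C']\le c_1/4$. Finally, $\mathcal C'\setminus E\subseteq G(R,h,n(R))$, and this event therefore has probability at least $c_1/2$. \qed

\section{Proof of main results}\label{s:proofs}

By induction on $R$, Proposition~\ref{p:step} has the following consequence. If $h\ge N$ and assumptions (a) and (b) hold at every power of two from $h$ to $R$, then
\begin{equation}\label{e:gates}
\P\big[D\cap\{|\Gamma_h|\ge\tfrac12(R/h)^{\gamma_0}\}\big]\ge c_1/2,\qquad\gamma_0:=\log_M2 .
\end{equation}
We write $H_R$ for the event that $\Hs$ has an occupied horizontal crossing. It is disjoint from $D$.

\subsection{Proof of Theorem~\ref{t:gates}}

Mixing gives $\chi(r)\to0$. By hypothesis neither $q$ nor $q^\star$ tends to zero, so both exceed $1/200$ at all large scales, by Proposition~\ref{p:finite}. Hence \eqref{e:bxp} holds at all large scales. Mixing also gives (b) for all large $R$, whatever the value of $h$. So \eqref{e:gates} holds for all $R\ge h$ once $h$ is large. \qed

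\subsection{Proof of Theorem~\ref{t:main}}

Call $t$ \emph{supercritical} if $q_t(r)\to0$, and \emph{subcritical} if $q_t^\star(r)\to0$. By monotonicity, the remaining parameters form an interval. For (i) and (ii) we must show that this interval has empty interior. Suppose that it does not.

By \eqref{e:desprinkle} and the summability of $\eps_k$, we have $\chi_t(r)\to0$ for almost every $t$. Choose two such parameters $a<b$ in the interval. By Proposition~\ref{p:finite}, both $q^\star_a(r)$ and $q_b(r)$ exceed $1/200$ for large $r$. By monotonicity, \eqref{e:bxp} then holds for all large $r$ and all $t\in[a,b]$.

For a large power of two $h$, let
\[
\Delta^h(t):=\sum_{k:\,2^k\ge h}\ \sum_{(A,B)\in\mathcal A(2^k,h)}\big(\Delta_k(A,t)+\Delta_k(B,t)\big).
\]
The lists do not depend on $t$. By \eqref{e:desprinkle}, the integral of $\Delta^h$ over $[a,b]$ is at most $2N\sum_{2^k\ge h}\eps_k$, which tends to zero as $h\to\infty$. By Fatou's lemma, $\liminf_h\Delta^h(t)=0$ for almost every $t\in[a,b]$.

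Fix such a $t$. By (H3) and \eqref{e:desprinkle}, we can choose $h$ so that (a) and (b) hold for $\P_t$ at every scale $R\ge h$. Thus \eqref{e:gates} holds for $\P_t$ and all powers of two $R\ge h$.

Let $t'>t$, and let $\mathcal S$ be as in (H2). Among any $n$ boxes $\Lambda_h(g)$ with $g\in h\Z^2$, the number filled by $\mathcal S$ has mean proportional to $n$ and variance $o(n^2)$ as $n\to\infty$, uniformly in the choice of the boxes. So with probability tending to one, some box is filled. As $\mathcal S$ is independent of $\Oc$, we deduce from \eqref{e:gates} that
\[
\liminf_{R\to\infty}\big(\P_{t'}[H_R]-\P_t[H_R]\big)\ge c_1/2,
\]
where $R$ runs through the powers of two. This holds for almost every $t\in[a,b]$ and every $t'>t$. Adding it along an increasing sequence of more than $2/c_1+1$ such parameters gives a probability larger than one. This contradiction proves (i) and (ii).

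For (iii), let $t>t_c$. By \eqref{e:desprinkle} there is $t'\in(t_c,t)$ for which $\chi_{t'}$ is summable. Then $q_{t'}$ is summable by Proposition~\ref{p:finite}, and so is $q_t$. By the Borel--Cantelli lemma, for all large $k$ the rectangles $[0,4^{k+1}]\times[0,4^k]$ and $[0,4^k]\times[0,4^{k+1}]$ are crossed in the long direction, and an occupied circuit surrounds $\Lambda_{4^k}$. The crossings link up into an unbounded component. The circuits make it unique and exclude unbounded vacant components. The case $t<t_c$ is the same, with $q^\star$ in place of $q$.

For (iv), choose $r_0$ such that $\chi_t(r)\le1/400$ for all $r\ge r_0$ and all $t$ near $t_c$. If $q_{t_c}(r)<1/200$ for some $r\ge r_0$, then the same holds for some $t<t_c$ by continuity. This $t$ would be supercritical by Proposition~\ref{p:finite}, contradicting (ii). Hence $q_{t_c}(r)\ge1/200$ for all $r\ge r_0$, and likewise for $q^\star$. So \eqref{e:bxp} holds at $t_c$, which gives the bounds on crossing probabilities. By mixing, for each $k$ and all large $r$, the probability that an occupied or a vacant path joins $\Lambda_r$ to $\partial\Lambda_{4^kr}$ is at most $3(1-c)^k$. Hence there is no unbounded component. \qed

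\subsection{Proof of Theorem~\ref{t:window}}

The sets $\Oc^t$ are symmetric and positively associated. Condition on the added discs or edges, whose range of dependence is at most two. This shows that covariances of distant increasing events for $\Oc^t$ are bounded by the corresponding supremum for $\Oc$. So we may fix $r_0$ such that $\chi_t(r)\le1/400$ for all $r\ge r_0$ and all $t\ge0$. By Proposition~\ref{p:finite} and the hypothesis, $q^\star_t(r)\ge q_0^\star(r)>1/200$ for all $r\ge r_0$. Fix a power of two $h\ge4Nr_0$ such that (b) holds at all scales $R\ge h$, for all $t$.

Let $R$ be a large power of four, put $\tau=R^{-\gamma'}$, and suppose that $q_\tau(R)>1/200$. By \eqref{e:finite}, we have $q_\tau(r)>1/200$ for all $r\in[r_0,R]$. Hence \eqref{e:gates} holds at scale $R$ for every $\Oc^t$ with $t\le\tau$.

Split $[0,\tau]$ into $\ell=\lceil8/c_1\rceil$ equal steps. One step fills a given box $\Lambda_h(g)$ with probability at least $(c\tau/\ell)^{Ch^2}$, independently for boxes at distance more than two. Take $\gamma'<\gamma_0/(Ch^2)$. Then, on the event in \eqref{e:gates}, one step fills some gate with probability at least $1/2$, provided that $R$ is large. So each step increases the probability of $H_R$ by at least $c_1/4$, which is impossible.

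Thus $q_{R^{-\gamma'}}(R)\le1/200$ for all large powers of four $R$. Given a large $r$, apply this with $R\in[\sqrt r,4\sqrt r]$, and use \eqref{e:finite} to pass from scale $R$ to scale $r$. The theorem follows with $\gamma=\gamma'/2$. \qed

\section{Other models}\label{s:models}

Poisson Boolean percolation with radii of finite second moment satisfies (H1)--(H3) with $\eps_k=0$. Indeed, the probability that one disc meets two subsets of $\Lambda_R$ at distance $\kappa R$ tends to zero. So we recover the sharp threshold of~\cite{ATT} without Talagrand's inequality. We now turn to models in which the dependence does not come from a Poisson process in the plane.

\subsection{Boolean percolation with dependent radii}

Let $\varphi:\R^2\to[a,b]$, with $0<a<b<\infty$, be a measurable random field. Let $\Oc$ be the union of the closed discs of centre $x$ and radius $\varphi(x)$, where $x$ runs over an independent Poisson process of intensity $t$. This is the model of~\cite{AT}. The notions of symmetry, association and mixing apply to $\varphi$ with the pointwise order.

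\begin{cor}
If $\varphi$ is symmetric, positively associated and mixing, then $0<t_c<\infty$, and parts (i), (ii) and (iv) of Theorem~\ref{t:main} hold.
\end{cor}

\begin{proof}
Given $\varphi$, increasing events are positively correlated, and their conditional probabilities increase with $\varphi$. This gives (H1). Events supported at distance more than $2b$ are conditionally independent. Their covariance is thus a covariance of two increasing $[0,1]$-valued functions of $\varphi$, supported on the $b$-neighbourhoods of the two sets. Writing these functions as integrals of indicators gives (H3) with $\eps_k=0$, uniformly in $t$.

For (H2), let $\mathcal S$ consist of discs of radius $a$ centred at the added points. Crossing probabilities are continuous in $t$, since a small change of intensity is unlikely to add a point to a bounded region. Comparison with constant radii $a$ and $b$ shows that $0<t_c<\infty$.
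\end{proof}

\subsection{Models with a sprinkled decoupling inequality}

Let $\mathcal I^u$ be the random interlacement set at level $u$ in $\Z^d$, $d\ge3$~\cite{Szn}. Open an edge of the plane $\Z^2\subseteq\Z^d$ if both its endpoints belong to $\mathcal I^u$. Hypothesis (H1) holds by~\cite{Tei}. Hypothesis (H2) holds because $\mathcal I^{u'}$ is the union of $\mathcal I^u$ and an independent interlacement at level $u'-u$.

Popov and Teixeira~\cite[Theorem~1.1]{PT} prove the following. For increasing events supported on two sets at distance $s$, the smaller of which has diameter $r$, and for $\eps\in(0,1)$,
\[
\P_u[A\cap B]\le\P_{(1+\eps)u}[A]\,\P_{(1+\eps)u}[B]+C(r+s)^d\exp(-c\,\eps^2us^{d-2}).
\]
So (H3) holds with $\eps_k=k^{-2}$ and summable errors, and parts (i)--(iii) of Theorem~\ref{t:main} apply.

\subsection{The consequence of self-duality}

Suppose that a family satisfying (H1)--(H3) is self-dual at a parameter $t_*$. More generally, suppose only that $\P_{t_*}[\cross(r,r)]$ stays away from $0$ and $1$. Then Theorem~\ref{t:main} forces $t_c=t_*$. This is the analogue of the Harris--Kesten theorem for the whole class.

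\section{Open problems}\label{s:open}

Our argument is planar. It uses box-crossing to attach a given arm to a given box at bounded cost, and we do not know whether Theorem~\ref{t:main} has an analogue in dimension three or higher without a rate of mixing.

In the plane, we do not know whether the summability of $\eps_k$ in (H3) can be weakened to $\eps_k\to0$. Hypothesis (H3) also leaves out models driven by infinite lines in the plane, where a single thin object correlates distant regions. Finally, it is natural to ask whether Kesten's scaling relations~\cite{Kes87} hold under the hypotheses of Theorem~\ref{t:window}.

\end{document}
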